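\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{esint}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{nb}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title[Collapsing hyperk\"ahler four-manifolds]
{Collapsing hyperk\"ahler four-manifolds, approximate moment maps and the
Gibbons-Hawking ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sun and Zhang \cite{SZ} described the collapsed limits of hyperk\"ahler
four-manifolds with bounded $L^2$ curvature. We study collapse to dimension
three with no bound on curvature or topology. We show that a hyperk\"ahler ball
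which is Gromov-Hausdorff close to a ball in $\R^3$ carries a moment map, up to
an error smaller than any power of its volume. It follows that, near each point
with tangent cone $\R^3$, a limit space is a Euclidean ball with a metric
$V|dy|^2$, where $V$ is positive and superharmonic. Every such metric occurs. In
particular, three-dimensional limits are topological manifolds on an open dense
set of full measure.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This note is concerned with the shape of a hyperk\"ahler four-manifold which
collapses to three dimensions, when nothing is assumed about its curvature or
its topology.

A Gromov-Hausdorff limit of manifolds with a lower Ricci bound has Euclidean
tangent cones at almost every point, by the work of Cheeger and Colding
\cite{CC97}, and their dimension is almost everywhere the same, by Colding and
Naber \cite{CoN}. We call it the dimension of the limit. A noncollapsed limit is
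a topological manifold on an open dense set \cite{CC97}. Whether this is true of
collapsed limits was a long-standing question \cite[Open Problem 3.4]{Naber}.
The topology is understood in dimension one \cite{KL} and, by recent work of
Bru\`e and Deng \cite{BD}, in dimension two. From dimension three on, the general
answer is negative: Hupp, Naber and Wang \cite{HNW} and Zhou \cite{Zhou} found
limits in which no open set is a manifold.

For Einstein four-manifolds much more is known, provided that the energy
$\int|\mathrm{Rm}|^2$ is bounded. Cheeger and Tian \cite{CT} proved that the
curvature then stays bounded away from finitely many points, so that the theory
of collapse with bounded curvature applies. Lott \cite{Lott} studied the
resulting limits in the almost Ricci-flat case, and Sun and Zhang \cite{SZ}
determined their structure in the hyperk\"ahler case. Over the smooth part of a
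three-dimensional limit, they recover the Gibbons-Hawking ansatz with a harmonic
potential. However, the energy of a collapsing sequence need not be
bounded.\footnote{This can happen even for closed Einstein four-manifolds; see
Ozuch \cite{Ozuch}.} The hyperk\"ahler manifolds of Anderson, Kronheimer and
LeBrun \cite{AKL} have infinitely many Taub-NUT centers, and Hattori
\cite{Hattori} showed that these can spread out continuously in the asymptotic
cones. In general the curvature may blow up near every point of the limit, and
then the methods of \cite{CT}, \cite{SZ} have nowhere to begin.

In this note we remove the energy bound. We prove that if a ball in a
hyperk\"ahler four-manifold is close to a ball in $\R^3$, then it carries a
harmonic map $u=(u^1,u^2,u^3)$ and a vector field $\xi$, of size comparable to
one, such that
$$|\nabla u^a-I_a\xi|\leq C_N\,(\mathrm{volume})^N$$
at every point, where $N$ can be taken as large as we please
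(Theorem~\ref{thmA}). With zero on the right, this would say that $\xi$ is a
triholomorphic Killing field with moment map $u$. We deduce that near any point
with tangent cone $\R^3$, a collapsed limit is a Euclidean ball with the metric
$V|dy|^2$ and a multiple of the measure $V\,dy$, for some positive
\textit{superharmonic} function $V$ (Theorem~\ref{thmB}). Conversely, all such
$V$ occur. This classifies three-dimensional limits of hyperk\"ahler
four-manifolds near their regular points, and answers the manifold question for
them in the affirmative. We do not determine the remaining closed null set (see
Remark~\ref{rmk1}).

When the curvature is bounded, the collapsing manifold is a circle bundle, and
one can find the moment map by integrating the three K\"ahler forms over the
fibers. We have no fibration. Instead we take a harmonic almost splitting map
$u$ and push the K\"ahler forms forward by it. This always gives three closed
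one-forms on a ball in $\R^3$. We show that their primitives, composed with $u$,
are much closer to a moment map than $u$ was, and we iterate as in Newton's
method. The point to be proved at each step is that most fibers of $u$ have a
single sheet. This comes from a superharmonicity property of $|\xi|^{-1}$ and its
powers, which is special to dimension four.

Section~\ref{sec2} recalls the Gibbons-Hawking ansatz and shows that all
superharmonic potentials arise from it in the limit. The approximate moment map
is constructed in Section~\ref{sec3}, and in Section~\ref{sec4} we use it to
identify the limit space.

\section{The Gibbons-Hawking ansatz and its limits}\label{sec2}

We begin by recalling the construction of Gibbons and Hawking \cite{GH}, and then
work out the spaces to which it collapses. For the potential theory used here,
see \cite{AG}.\\

Let $U\subset\R^3$ be an open ball, $S\subset U$ a finite set and $\epsilon>0$.
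Let $V>0$ be a function such that $V-\sum_{z\in S}\epsilon/(2|y-z|)$ is harmonic
on $U$. There is a circle bundle over $U\setminus S$ with a connection $\theta$
such that $\epsilon\,d\theta=\star dV$, and the metric
\begin{equation}\label{GH}
V|dy|^2+\epsilon^2V^{-1}\theta^2
\end{equation}
extends to a smooth hyperk\"ahler metric when one point is added over each
$z\in S$. If $\epsilon\xi$ is the generator of the circle action, then, with a
suitable choice of the complex structures and of the sign of $\xi$,
$$\nabla y^a=I_a\xi\quad(a=1,2,3),\qquad|\xi|^2=V^{-1}.$$
The orbits have length $2\pi\epsilon V^{-1/2}$. The orbit space has the metric
$V|dy|^2$, and the volume pushes forward to $2\pi\epsilon V\,dy$. If we let
$\epsilon\to0$ and allow $S$ to grow, we are led to the following spaces.

\begin{defn}
Let $V:U\to(0,\infty]$ be superharmonic, that is, lower semicontinuous and
locally integrable with the super-mean-value property. The \textit{$V$-length} of
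a rectifiable curve $\gamma$ in $U$ is $\int_\gamma\sqrt V\,ds$, and $d_V(y,y')$
is the infimum of the $V$-lengths of curves from $y$ to $y'$. We call
$(U,d_V,V\,dy)$ a \textit{Gibbons-Hawking limit}.
\end{defn}

Recall that $V\in L^2_{\mathrm{loc}}$, that $V$ is locally bounded below by a
positive constant, and that $V*\kappa\leq V$ for every radial mollifier $\kappa$.
Averaging over broken line segments and applying H\"older's inequality, we get
\begin{equation}\label{holder}
d_V(y,y')\leq C\|V\|_{L^2(U')}^{1/2}\,|y-y'|^{1/4}
\end{equation}
for $y,y'$ in a ball $U'\Subset U$. So $d_V$ induces the usual topology. The next
proposition is in the spirit of Hattori's convergence results \cite{Hattori}.

\begin{prop}\label{converse}
Every point $y_0$ of a Gibbons-Hawking limit is the center of a ball which is,
up to a constant factor in the measure, the measured Gromov-Hausdorff limit of
relatively compact balls in hyperk\"ahler four-manifolds, with volumes tending to
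zero.
\end{prop}
\begin{proof}
Take balls $U''\Subset U'\Subset U$ centered at $y_0$. By the Riesz
decomposition, $V=H+\int d\lambda(z)/(2|y-z|)$ on $U'$, with $H$ harmonic and
$\lambda$ a finite measure on $U'$. Choose finite sets $S_i\subset U'$ such that
$\frac1i\sum_{z\in S_i}\delta_z\to\lambda$ weakly, and put
$$V_i=H+\sum_{z\in S_i}\frac1{2i|y-z|}.$$
Then $V_i\to V$ in $L^2(U'')$, and $\liminf V_i(y_i)\geq V(y)$ whenever
$y_i\to y\in U'$. In particular $V_i\geq c>0$ on $U''$ for large $i$. Consider
the metrics (\ref{GH}) over $U''$ with potential $V_i$ and $\epsilon=1/i$. Their
orbits shrink uniformly and their volumes, multiplied by $i/2\pi$, push forward
to $V_i\,dy\to V\,dy$. It remains to show that $d_{V_i}\to d_V$ uniformly near
$y_0$.

By (\ref{holder}) the $d_{V_i}$ are equicontinuous. Since $V_i\geq c$, almost
minimizing curves between points near $y_0$ have bounded Euclidean length and
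stay in a fixed compact subset of $U''$. The Arzel\`a-Ascoli theorem and the
semicontinuity just noted give $\liminf d_{V_i}\geq d_V$. Conversely, let
$\gamma$ be a curve in $U''$ and $\kappa$ a radial mollifier of small radius
$\rho$. By Jensen's inequality, the $\kappa$-average of the $V_i$-lengths of the
translates of $\gamma$ is at most the $(V_i*\kappa)$-length of $\gamma$. The
latter tends to the $(V*\kappa)$-length, which is at most the $V$-length.
Translating the endpoints costs $O(\rho^{1/4})$ by (\ref{holder}). Hence
$\limsup d_{V_i}\leq d_V$.
\end{proof}

\section{Harmonic maps, fluxes and approximate moment maps}\label{sec3}

Throughout this section $(M,g,I_1,I_2,I_3)$ is a hyperk\"ahler four-manifold, not
necessarily complete, with $I_1I_2=I_3$. The letter $C$ denotes absolute
constants. We write $\{f,f'\}_a=\langle I_a\nabla f,\nabla f'\rangle$. Since
$I_a$ is parallel and skew, $I_a\nabla f$ is divergence free for every smooth
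$f$.

\begin{defn}
For a smooth map $u=(u^1,u^2,u^3)$ from an open subset of $M$ to $\R^3$, put
$$\xi=-\frac13\sum_aI_a\nabla u^a,\qquad E^a=\nabla u^a-I_a\xi.$$
We call $E=E_u=(E^1,E^2,E^3)$ the \textit{defect} of $u$. We also introduce the
matrices
$$\Gamma_u^{ab}=\langle\nabla u^a,\nabla u^b\rangle,\qquad
Q^{ad}=\frac12\sum_{b,c}\varepsilon_{dbc}\{u^b,u^c\}_a.$$
\end{defn}

The defect is the orthogonal projection of the triple $(\nabla u^a)$ away from
the triples of the form $(I_a\zeta)$. Thus $|\nabla u|^2=3|\xi|^2+|E|^2$. If
$E=0$, then $u$ is a moment map for $\xi$ and $\Gamma_u=Q=|\xi|^2\Id$.

\begin{lem}\label{algebra}$\mbox{}$
\begin{enumerate}
\item[(1)] At each point, the triple $\big(\sum_dQ^{ad}\nabla u^d\big)_{a=1,2,3}$
is of the form $(I_a\zeta)$.
\item[(2)] Let $\Omega\subset M$ be open and relatively compact, $u$ smooth near
$\overline\Omega$, and $\tilde u$ harmonic with $\tilde u-u\in W^{1,2}_0(\Omega)$.
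Then
$$\int_\Omega|E_u|^2=\int_\Omega|E_{\tilde u}|^2
+\frac23\int_\Omega|\nabla(u-\tilde u)|^2.$$
\end{enumerate}
\end{lem}
\begin{proof}
(1) Choose a unit vector $n$ orthogonal to the three gradients and write
$\nabla u^b=\sum_jT^{bj}I_jn$. Then
$\{u^b,u^c\}_a=\sum_{j,k}\varepsilon_{ajk}T^{bj}T^{ck}$. So $Q$ is the adjugate
of $T$, and $\sum_dQ^{ad}\nabla u^d=(\det T)I_an$.

(2) Expanding $9|\xi|^2=|\sum_aI_a\nabla u^a|^2$ gives
\begin{equation}\label{null}
|E|^2=\frac23|\nabla u|^2-\frac13\sum_{a,b,c}\varepsilon_{abc}\{u^a,u^b\}_c.
\end{equation}
As the fields $I_c\nabla f$ are divergence free, the integral of the last sum
does not change when an element of $W^{1,2}_0(\Omega)$ is added to $u$. Now use
$\int|\nabla u|^2=\int|\nabla\tilde u|^2+\int|\nabla(u-\tilde u)|^2$.
\end{proof}

Suppose now that $u$ is harmonic. Since $M$ is Ricci-flat and the $I_a$ are
parallel, the rough Laplacian annihilates $\nabla u^a$, $\xi$ and $E^a$. Hence
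\begin{equation}\label{bochner}
\Delta|\xi|^2=2|\nabla\xi|^2,\qquad\Delta|E|^2=2|\nabla E|^2.
\end{equation}
For a true moment map, $|\xi|^{-2}$ is the harmonic potential of the
Gibbons-Hawking ansatz. The following lemma is what remains of this for an
approximate one.\footnote{It is an improved Kato inequality. Weighted Hessian
estimates of a similar kind, with a smaller exponent, appear in Cheeger-Naber
\cite[Section 1]{CN}.}

\begin{lem}\label{super}
For each $q\in(0,1)$ there are $K\geq1$ and $c>0$ with the following property. If
$u$ is harmonic and $|E|\leq\delta$, where $\delta>0$, then
$$w=|\xi|^2+K|E|^2+K^2\delta^2$$
is subharmonic and satisfies $-\Delta w^{-q}\geq c\,w^{-1-q}|\nabla^2u|^2$.
\end{lem}
\begin{proof}
Let $\Lambda^-$ be the space of skew endomorphisms commuting with all the $I_a$,
and decompose the endomorphism $\nabla\xi$ orthogonally as
$$\nabla\xi=\alpha+\sum_b\alpha_bI_b+J+\sum_bI_bJ_b,\qquad
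\alpha,\alpha_b\in\R,\quad J,J_b\in\Lambda^-.$$
The skew part of $I_a\nabla\xi$ is
$\alpha I_a+\sum_{b,c}\varepsilon_{abc}\alpha_bI_c-J_a$. Since
$\nabla^2u^a=I_a\nabla\xi+\nabla E^a$ is symmetric for each $a$, we get
$|\nabla\xi-J|\leq C|\nabla E|$. Now $J$ is a multiple of an orthogonal complex
structure, so $|J\xi|=\frac12|J||\xi|$ in the Hilbert-Schmidt norm. Therefore
$$|\nabla w|\leq|\xi|\big(|\nabla\xi|+C|\nabla E|\big)+2K\delta|\nabla E|
\leq\sqrt w\,\big(|\nabla\xi|+C|\nabla E|\big),$$
with $C$ independent of $K$. By (\ref{bochner}),
$\Delta w=2|\nabla\xi|^2+2K|\nabla E|^2\geq\frac23|\nabla^2u|^2$, and the
Cauchy-Schwarz inequality gives
$$|\nabla w|^2\leq\tfrac12\big(1+C^2/K\big)\,w\Delta w.$$
Choose $K$ with $(1+q)(1+C^2/K)<2$. The lemma follows from
$$-\Delta w^{-q}=q\,w^{-q-2}\big(w\Delta w-(1+q)|\nabla w|^2\big).\qedhere$$
\end{proof}

Unless stated otherwise, $w$ is the function belonging to $q=5/6$. Put
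$\tau=Q/w-\Id$. The entries of $\Gamma_u-w\Id$ and $Q-w\Id$ are sums of terms
which are bilinear in $(\xi,E)$, quadratic in $E$, or constant multiples of
$\delta^2$. As $\delta\leq\sqrt w$, we have
\begin{gather}
|\nabla u|^2\leq3w,\qquad|\nabla w|\leq C\sqrt w\,|\nabla^2u|,\qquad
|\Gamma_u-w\Id|\leq C\delta\sqrt w,\label{gram}\\
|\tau|\leq\frac{C\delta}{\sqrt w},\qquad
|\nabla\tau|\leq C\Big(\frac{\delta|\nabla^2u|}{w}
+\frac{|\nabla E|}{\sqrt w}\Big).\label{tau}
\end{gather}

We shall use the following standard facts about balls $B=B(x,\rho)$ in a
Ricci-flat four-manifold, with $B(x,10\rho)$ relatively compact. None of them
needs a lower volume bound; see \cite{SC}, \cite{HK}, \cite{BB}.
\begin{enumerate}
\item[(a)] The Bishop-Gromov inequality holds, and so do the weak $L^1$ and the
$L^p$ $(p>1)$ bounds for the maximal function.
\item[(b)] The Poincar\'e inequality
$\fint_B|f-\fint_Bf|\leq C\rho\fint_B|\nabla f|$ holds. Consequently
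$|f(x)-f(x')|\leq Cd(x,x')(f^*(x)+f^*(x'))$ for smooth $f$, where $f^*$ is the
maximal function of $|\nabla f|$ over radii at most $4d(x,x')$.
\item[(c)] If $f\geq0$ is subharmonic on $2B$, then $\sup_Bf\leq C\fint_{2B}f$.
\item[(d)] If $f>0$ is superharmonic on $4B$, then
$(\fint_Bf^{9/5})^{5/9}\leq C\inf_Bf$. (Moser's iteration gives this for every
exponent less than $2$.)
\end{enumerate}
We shall also use the almost splitting theorem of Cheeger and Colding
\cite{CC96}, in the form recalled in \cite[Section 1]{CN}. Consider pointed
Ricci-flat manifolds with relatively compact balls of radii tending to infinity.
Suppose they carry harmonic maps $\psi_j$ to $\R^k$, vanishing at the base
points, such that on every fixed ball the gradients are bounded and the averages
of $|\Gamma_{\psi_j}-\Id|$ and $|\nabla^2\psi_j|^2$ tend to zero. Then a
subsequence converges to a product $\R^k\times Y$, with $Y$ a length space, and
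$\psi_j$ converges to the projection. Conversely, if the limit is
$\R^k\times Y$, then such maps exist, and one may assume
$|\nabla\psi_j^a|\leq1+o(1)$.

Collapse enters the construction only through the next lemma.

\begin{lem}\label{collapse}
There are $R\geq2$ and $\eta_1>0$ with the following property. Let $B(x,10R\rho)$
be relatively compact and let $\psi:B(x,R\rho)\to\R^3$ be harmonic. If
$$\fint_{B(x,R\rho)}|\Gamma_\psi-\Id|\leq\eta_1,\qquad
\vol B(x,\rho)\leq\eta_1\rho^4,$$
then $|\psi(x')-\psi(x)|\geq\rho/2$ whenever $\rho\leq d(x,x')\leq2\rho$.
\end{lem}
\begin{proof}
Otherwise there are counterexamples $\psi_j$ with $\rho=1$, $R=j$ and
$\eta_1=j^{-5}$, and we may assume that they vanish at the centers. On every
fixed ball the average of $|\Gamma_{\psi_j}-\Id|$ tends to zero by (a). The
gradients are bounded by (c). The average of $|\nabla^2\psi_j|^2$ tends to zero
by Bochner's formula and the cutoff functions of \cite{CC96}. So we get a limit
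$\R^3\times Y$. A collapsed limit of four-manifolds has Hausdorff dimension at
most three \cite[Theorem 3.1]{CC97}, hence $Y$ is a point. The limit of $\psi_j$
is then an isometry, which is a contradiction.
\end{proof}

Fix $p\in M$, and write $B_\rho=B(p,\rho)$, $v=\vol B_1$ and $m=v^{-1}\vol$. We
say that $(M,p)$ is \textit{$\eta_*$-close to $\R^3$} if $B_{1/\eta_*}$ has
compact closure and its pointed Gromov-Hausdorff distance from the ball of the
same radius in $\R^3$ is less than $\eta_*$.

\begin{lem}\label{start}
For each $\eta>0$ there is $\eta_*\in(0,1/100)$ such that, if $(M,p)$ is
$\eta_*$-close to $\R^3$, then there is a harmonic map $u_0:B_{10}\to\R^3$ with
$u_0(p)=0$, $|\nabla u_0|\leq2$ and
$$|E_{u_0}|\leq\eta,\qquad\fint_{B_{10}}|\Gamma_{u_0}-\Id|\leq\eta,\qquad
\big||u_0(x)-u_0(x')|-d(x,x')\big|\leq\eta\quad(x,x'\in B_{10}).$$
\end{lem}
\begin{proof}
The almost splitting theorem gives a map $u$ on $B_{20}$ with small Hessian in
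the mean and with all these properties except the bound on the defect. By (b),
the functions $\Gamma_u^{ab}$ and $\{u^a,u^b\}_c$ are close in the mean to their
averages. Choose a point at which all of them are close to their averages, and a
unit vector $n$ at this point orthogonal to the $\nabla u^a$. Both $(I_an)$ and,
approximately, $(\nabla u^a)$ are orthonormal bases of $n^\perp$. So there is
$T\in O(3)$ such that $u_0=Tu$ has small defect at this point. By (\ref{null}),
$|E_{u_0}|^2$ is a linear combination, with bounded coefficients, of the
functions above. Hence it is small in the mean on $B_{20}$, and it is small
everywhere on $B_{10}$ by (\ref{bochner}) and (c).
\end{proof}

We fix an absolute constant $\eta_0>0$ which is small compared with $\eta_1$ and
$1/R$. The number $\eta\leq\eta_0$ will be chosen in the proof of
Theorem~\ref{thmA}, and from now on $u_0$ is as in Lemma~\ref{start}.

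\begin{defn}\label{chart}
A \textit{$\delta$-chart of radius $r$} is a proper harmonic map
$u:D\to\{|y|<r\}$, defined on a connected open set with $p\in D\subset B_{10}$,
such that $|E_u|\leq\delta$ and
\begin{equation}\label{close}
|u-u_0|+|\nabla u-\nabla u_0|\leq\eta_0\quad\text{on }D.
\end{equation}
\end{defn}

For instance, $u_0$ is an $\eta$-chart of radius $3$ on the component of
$\{|u_0|<3\}$ containing $p$. Our aim is to improve a given chart, at the cost of
shrinking it a little.

So let $u:D\to\{|y|<r\}$ be a $\delta$-chart with $2\leq r\leq3$, and let
$0<t\leq1/100$. We write $X\lesssim Y$ if $X\leq\exp(Ct^{-4})Y$, and we put
$\Lambda=\exp(C_1t^{-4})$, where $C_1$ is an absolute constant which is large
compared with the finitely many constants $C$ below. Let $c_1=\eta_1/5^4$. We
assume that we are given a scale $s$ with
\begin{equation}\label{scale}
\delta\leq s^{20},\qquad v\leq c_1s^4,\qquad s\leq\Lambda^{-1}.
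\end{equation}
Note that $D\subset B_4$ and $|\nabla u|\leq3$. So $w\leq C$ and $m(D)\leq C$,
and $\vol B(x,\rho)\leq\eta_1\rho^4$ for $x\in D$ and $s\leq\rho\leq1$.

For $0\leq k\leq7$, let $\Omega_k$ be the component of $\{|u|<r-kt\}$ containing
$p$. The map $u:\Omega_k\to\{|y|<r-kt\}$ is proper. Following minimizing
geodesics, we see that $B_{3/2}\subset\Omega_k$, and that
$B(x,t/4)\subset\Omega_{k-1}$ for $x\in\Omega_k$, $k\geq1$. We can cover
$\Omega_k$ by at most $Ct^{-4}$ balls of radius $t/100$ centered in $\Omega_k$,
each of measure at least $t^4/C$. Since $\Omega_k$ is connected, any two of these
balls are joined by a chain of such balls. Applying (b), (c) and (d) along
chains, we obtain the following inequalities for functions $f$ on $\Omega_{k-1}$:
\begin{align}
\textstyle\int_{\Omega_k}|f|\,dm&\lesssim\textstyle\int_{\Omega_{k-1}}|\nabla f|\,dm
&&\text{if }m(\{f=0\}\cap\Omega_k)\geq1/2,\label{P}\\
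\textstyle\sup_{\Omega_k}f&\lesssim\textstyle\int_{\Omega_{k-1}}f\,dm
&&\text{if }f\geq0,\ \Delta f\geq0,\label{M}\\
\|f\|_{L^{9/5}(\Omega_k,m)}&\lesssim\textstyle\inf_{\Omega_k}f
&&\text{if }f>0,\ \Delta f\leq0.\label{H}
\end{align}
A suitable function of $|u|$ gives a cutoff which equals $1$ on $\Omega_k$, has
compact support in $\Omega_{k-1}$, and has Laplacian bounded by $Ct^{-2}$.

By (\ref{close}) and (\ref{gram}), $\int_{B_1}w\,dm\geq1/2$. So (\ref{H}) applies
to $w^{-5/6}$ with a bounded right hand side. Integrating Lemma~\ref{super} and
(\ref{bochner}) against the cutoffs, we get
\begin{equation}\label{basic}
\int_{\Omega_1}w^{-3/2}dm\lesssim1,\qquad
\int_{\Omega_2}w^{-11/6}|\nabla^2u|^2dm\lesssim1,\qquad
\int_{\Omega_1}|\nabla E|^2dm\lesssim\delta^2.
\end{equation}

We now push forward to $\R^3$. Put $\Omega=\Omega_3$ and $\sigma=s^2$. Let
$\kappa\geq0$ be a smooth radial function on $\R^3$ with integral $1$, supported
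in $\{|y|\leq\sigma\}$, with $\kappa\leq C\sigma^{-3}$ and
$|\nabla\kappa|\leq C\sigma^{-4}$. For $y$ in the ball
$Y=\{|y|<r-\frac72t\}$, the function $\kappa(y-u)$ has compact support in
$\Omega$. For a bounded Lipschitz function $f$ on $\Omega$, define the
\textit{flux}
$$W_f(y)=\int_\Omega\kappa(y-u)\,f\,w\,dm,\qquad y\in Y,$$
and write $W=W_1$. Observe that, by (\ref{scale}),
$\delta\sigma^{-4}\leq\delta^{3/5}\leq s^{12}$.

\begin{lem}\label{flux}
We have
\begin{equation}\label{dW}
\partial_bW_f(y)=\int_\Omega\kappa(y-u)\langle\nabla f,\nabla u^b\rangle\,dm
+O\big(\delta\sigma^{-4}\sup|f|\big).
\end{equation}
In particular, $|W-c_0|\leq C\delta\sigma^{-4}$ on $Y$ for a constant
$c_0\in[1/C,C]$.
\end{lem}
\begin{proof}
Since $u^b$ is harmonic,
$\int_\Omega\langle\nabla(f\kappa(y-u)),\nabla u^b\rangle\,dm=0$. That is,
$$\int_\Omega\kappa(y-u)\langle\nabla f,\nabla u^b\rangle\,dm
=\sum_c\int_\Omega f\,(\partial_c\kappa)(y-u)\,\Gamma_u^{cb}\,dm,$$
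and (\ref{dW}) follows from (\ref{gram}). For $f=1$ it shows that
$|\nabla W|\leq C\delta\sigma^{-4}$. Finally, $\int_YW\,dy$ lies between
$\int_{B_1}w\,dm\geq1/2$ and $\int_\Omega w\,dm\leq C$.
\end{proof}

In what follows, a prime on $u$, $w$, $\tau$ or $dm$ refers to the variable $x'$.
Define a measure on $\Omega_5\times\Omega$ by
$$d\Pi=\kappa(u-u')\,w\,w'\,dm\,dm'.$$
It is carried by the pairs $(x,x')$ which lie nearly in the same fiber of $u$.
Both of its marginals are at most $Cw\,dm$, because $W\leq C$. The next lemma
says that most fibers have only one sheet.

\begin{lem}\label{sheet}
$\Pi\{d(x,x')>2s\}\lesssim s^{1/5}$.
\end{lem}
\begin{proof}
For $x\in\Omega_4$, let $f_x(x')=\min\{1,(d(x,x')/s-1)_+\}$ and
$$P(x)=W_{f_x}(u(x)).$$
This is the flux through the fiber of $x$ which is carried by points far from
$x$. As $\Pi\{d>2s\}\leq\int_{\Omega_5}wP\,dm$, it is enough to show that
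$\int_{\Omega_5}P\,dm\lesssim s^{1/5}$. We shall do this by means of (\ref{P}).

First we show that $P$ vanishes on a large set. Let $G$ be the set of $x\in B_1$
such that $\fint_{B(x,\rho)}|\Gamma_u-\Id|\leq\eta_1$ for all $\rho\leq1/2$. By
(\ref{close}) and the maximal inequality, $m(B_1\setminus G)\leq
C\eta_0/\eta_1\leq1/2$. Let $x\in G$ and $x'\in\Omega$, with $d=d(x,x')\geq s$.
If $d\leq1/R$, Lemma~\ref{collapse} with $\rho=\max\{s,d/2\}$ gives
$|u-u'|\geq s/2>\sigma$. If $d>1/R$, then $|u-u'|\geq1/R-3\eta_0>\sigma$ by
(\ref{close}) and Lemma~\ref{start}. Hence $P=0$ on $G$.

Next we estimate the gradient. Let $A_x=\{x':s\leq d(x,x')\leq2s\}$. The function
$P$ is locally Lipschitz. Differentiating $f_x$ in $x$, and using (\ref{dW}) for
the dependence on $u(x)$ together with $|\nabla u||\nabla u'|\leq C(w+w')$, we
find that almost everywhere
\begin{equation}\label{dP}
|\nabla P|(x)\leq\frac Cs\int_{A_x}\kappa(u-u')(w+w')\,dm'+Cs^{12}.
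\end{equation}
Write $B=B(x,Rs)$ and $\bar w=\fint_Bw$. Call $x\in\Omega_4$ \textit{good} if
$$\bar w\geq s^{4/5}\qquad\text{and}\qquad
(Rs)^2\fint_B|\nabla^2u|^2\leq\eta_2s^{4/5},$$
where $\eta_2$ is a small absolute constant. At a good point, (b) and
(\ref{gram}) give
$$\fint_B|\Gamma_u-\bar w\Id|\leq
CRs\,\bar w^{1/2}\Big(\fint_B|\nabla^2u|^2\Big)^{1/2}+C\delta
\leq\big(C\sqrt{\eta_2}+Cs\big)\bar w\leq\eta_1\bar w.$$
So Lemma~\ref{collapse} applies to $u/\sqrt{\bar w}$ with $\rho=s$, and shows
that $|u-u'|\geq s^{7/5}/2>\sigma$ for $x'\in A_x$. Thus the integral in
(\ref{dP}) vanishes at good points.

Let $Z$ be the set of points of $\Omega_4$ which are not good, and
$Z^+\subset\Omega_3$ the set of points within distance $2s$ of a point of $Z$. If
$x'\in Z^+$, then $B(x',2Rs)$ contains the ball $B(x,Rs)$ of some $x\in Z$. By
Jensen's inequality and (a),
$$\fint_{B(x',2Rs)}\big(w^{-3/2}+|\nabla^2u|^2\big)\geq s^{-6/5}/C.$$
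We integrate this over $Z^+$. By Fubini's theorem, (a) and (\ref{basic}), we get
$m(Z^+)\lesssim s^{6/5}$. Moreover,
$$\int_Z\int_{A_x}\kappa(u-u')(w+w')\,dm'dm
\leq\int_{Z^+}W(u')\,dm'+\int_ZW(u)\,dm\leq Cm(Z^+).$$
So (\ref{dP}) gives $\int_{\Omega_4}|\nabla P|\,dm\lesssim s^{1/5}$, and
(\ref{P}) completes the proof.
\end{proof}

\begin{prop}\label{improve}
Under the assumptions (\ref{scale}), there is a map $\tilde u$ on a subset of $D$
which has all the properties of a $(\Lambda\delta s^{1/30})$-chart of radius
$r-8t$, except that (\ref{close}) is replaced by
$$|\tilde u-u|+|\nabla\tilde u-\nabla u|\leq\Lambda\delta^{3/5}.$$
\end{prop}
\begin{proof}
Consider the matrix valued function
$$A(y)=\int_\Omega\kappa(y-u)\,Q\,dm,\qquad y\in Y.$$
Its rows are the smoothed push-forwards of the three K\"ahler forms, and they are
closed one-forms. Indeed, $\{u^c,u^b\}_a=\sum_d\varepsilon_{cbd}Q^{ad}$, and
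$I_a\nabla u^c$ is divergence free, so that
$$0=\int_\Omega\langle I_a\nabla u^c,\nabla(\kappa(y-u))\rangle\,dm
=-\sum_{b,d}\varepsilon_{cbd}\,\partial_bA^{ad}(y).$$
Hence there is a map $\Phi:Y\to\R^3$ with $\Phi(0)=0$ and
$c_0\partial_d\Phi^a=A^{ad}$. By (\ref{tau}) and Lemma~\ref{flux},
$|A-c_0\Id|\leq C\delta^{3/5}$. So $\hat u=\Phi\circ u$ is smooth on $\Omega_4$
and satisfies $|\nabla\hat u-\nabla u|\leq C\delta^{3/5}$.

Let us estimate the defect of $\hat u$. At $x\in\Omega_5$ we have
$c_0\nabla\hat u^a=\sum_dA^{ad}(u)\nabla u^d$, where
$$A(u)=\frac{W(u)}{w}\,Q+\int_\Omega\kappa(u-u')\,w'\,(\tau'-\tau)\,dm'.$$
The first term contributes nothing to the defect, by Lemma~\ref{algebra}(1).
Therefore
$$|E_{\hat u}|\leq C\sqrt w\int_\Omega\kappa(u-u')\,w'\,|\tau'-\tau|\,dm',$$
and the Cauchy-Schwarz inequality, with $W\leq C$, gives
\begin{equation}\label{Ehat}
\int_{\Omega_5}|E_{\hat u}|^2dm\leq C\int|\tau-\tau'|^2\,d\Pi.
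\end{equation}
We bound the right hand side by interpolation. On the one hand, (\ref{tau}),
(\ref{basic}) and the bound on the marginals of $\Pi$ give
\begin{equation}\label{L3}
\int|\tau-\tau'|^3\,d\Pi\leq C\int_\Omega|\tau|^3w\,dm
\leq C\delta^3\int_\Omega w^{-1/2}dm\lesssim\delta^3.
\end{equation}
On the other hand, taking norms on $(\Omega_2,m)$,
$$\|\nabla\tau\|_{6/5}\leq
C\delta\,\|w^{-11/12}\nabla^2u\|_2\,\|w^{-1/12}\|_3
+C\|\nabla E\|_2\,\|w^{-1/2}\|_3\lesssim\delta.$$
So the maximal function $\tau^*$ of $|\nabla\tau|$ over radii at most $8s$
satisfies $\int_\Omega\tau^*dm\lesssim\delta$. By (b) and the bound on the
marginals,
\begin{equation}\label{L1}
\int_{\{d\leq2s\}}|\tau-\tau'|\,d\Pi\leq Cs\int_\Omega\tau^*\,dm\lesssim s\delta.
\end{equation}
We apply H\"older's inequality with (\ref{L3}) and (\ref{L1}) on $\{d\leq2s\}$,
and with (\ref{L3}) and Lemma~\ref{sheet} on $\{d>2s\}$. Then (\ref{Ehat}) becomes
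$$\int_{\Omega_5}|E_{\hat u}|^2dm\lesssim
(s\delta)^{1/2}\delta^{3/2}+(s^{1/5})^{1/3}\delta^2\lesssim\delta^2s^{1/15}.$$

Now let $\tilde u$ be the harmonic map on $\Omega_5$ with
$\tilde u-\hat u\in W^{1,2}_0(\Omega_5)$. By Lemma~\ref{algebra}(2), the
integrals of $|E_{\tilde u}|^2$ and $|\nabla(\tilde u-\hat u)|^2$ over $\Omega_5$
are $\lesssim\delta^2s^{1/15}$. The functions $|E_{\tilde u}|^2$ and
$|\nabla(\tilde u-u)|^2$ are subharmonic, so (\ref{M}) gives
$$|E_{\tilde u}|\lesssim\delta s^{1/30},\qquad
|\nabla(\tilde u-u)|\lesssim\delta^{3/5}\qquad\text{on }\Omega_6.$$
Add a constant to $\tilde u$ so that $\tilde u(p)=u(p)$. Integrating along chains
of balls, we get $|\tilde u-u|\lesssim\delta^{3/5}$ on $\Omega_7$. In particular
$|\tilde u-u|\leq t/2$ there, by (\ref{scale}). Hence the component of
$\{x\in\Omega_7:|\tilde u|<r-8t\}$ containing $p$ is relatively compact in
$\Omega_7$, and $\tilde u$ maps it properly to $\{|y|<r-8t\}$.
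\end{proof}

Iterating this proposition gives our first main result.

\begin{thm}\label{thmA}
There are constants $\eta_*>0$ and $C_N$ $(N=1,2,\dots)$ with the following
property. Let $(M,p)$ be a hyperk\"ahler four-manifold which is $\eta_*$-close to
$\R^3$, and let $v=\vol B(p,1)$. Then for each $N$ there is a $(C_Nv^N)$-chart of
radius $2$. In particular, there are a harmonic map $u:B(p,3/2)\to\R^3$ and a
vector field $\xi$ with
$$|\nabla u^a-I_a\xi|\leq C_Nv^N,\qquad|\xi|\leq2,\qquad
\fint_{B(p,1)}|\xi|^2\geq\frac12.$$
\end{thm}
\begin{proof}
Put $t_j=1/(100j^2)$, $\Lambda_j=\exp(C_1t_j^{-4})$, $\delta_1=\eta$ and
$\delta_{j+1}=\delta_j^{1+1/1000}$. As $\log\Lambda_j$ grows polynomially and
$\log(1/\delta_j)$ exponentially, we can fix $\eta$ so small that
$$\Lambda_j\leq\delta_j^{-1/1500}\ \text{ for all }j,\qquad
\sum_j\Lambda_j\delta_j^{3/5}\leq\eta_0/2.$$
This determines $\eta_*$, by Lemma~\ref{start}. We start from the
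$\delta_1$-chart $u_0$ of radius $3$. As long as $\delta_j\geq(v/c_1)^5$, the
conditions (\ref{scale}) hold with $t=t_j$ and $s=\delta_j^{1/20}$, and
Proposition~\ref{improve} turns a $\delta_j$-chart into a $\delta_{j+1}$-chart.
Since $\sum8t_j<1/5$, after finitely many steps we reach a $(v/c_1)^5$-chart of
radius greater than $14/5$, which satisfies (\ref{close}) with $\eta_0/2$ in
place of $\eta_0$.

Now take $t=1/(20000N)$ and $s=(v/c_1)^{1/4}$. If $v$ is smaller than some
$v(N)>0$, then $s\leq\Lambda^{-1}$, $\Lambda s^{1/30}\leq v^{1/200}$ and
$200N\Lambda s^{12}\leq\eta_0/2$. So we can apply Proposition~\ref{improve}
another $200N$ times, and we obtain a $v^N$-chart of radius greater than $2$. If
$v\geq v(N)$, we take $u_0$ itself and choose $C_N$ large. In both cases we
restrict to the component of $\{|u|<2\}$ containing $p$. The bounds on $\xi$
follow from (\ref{close}) and $|\nabla u|^2=3|\xi|^2+|E|^2$.
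\end{proof}

\section{Moment maps, superharmonic potentials and the limit space}\label{sec4}

In this section we pass to the limit. Let $(M_i,p_i)$ be hyperk\"ahler
four-manifolds which are $\eta_*$-close to $\R^3$, with
$v_i=\vol B(p_i,1)\to0$. Suppose that the balls $B(p_i,10)$, with the measures
$m_i=v_i^{-1}\vol$, converge in the measured Gromov-Hausdorff sense to
$(X,d,\nu,p)$. Note that $\nu$ has full support. We pass to subsequences without
comment.

By Theorem~\ref{thmA} there are $\delta_i$-charts $u_i$ of radius $2$ with
$\delta_i\to0$. Fix $t=1/100$, so that the constants in $\lesssim$ are absolute,
and choose $s_i\to0$ satisfying (\ref{scale}). We use the notation of
Section~\ref{sec3} for these data, and we may assume that the constants of
Lemma~\ref{flux} converge to some $c_0>0$. The $u_i$ converge uniformly to a
Lipschitz map $\mu:B(p,3/2)\to\R^3$. Put
$$U=\{|y|<1\},\qquad O=\mu^{-1}(U).$$
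By (\ref{close}), $|u_i|$ differs from $d(p_i,\cdot)$ by at most $2\eta_0$. So
$B(p,1/2)\subset O$, the map $\mu:O\to U$ is proper, and for $y\in U$ the
integrals defining the fluxes are taken over $B(p_i,4/3)\subset\Omega_5$.

The functions $w_i$ are bounded, and have bounded Dirichlet energy on $\Omega_2$
by (\ref{gram}) and (\ref{basic}). By the Poincar\'e inequality, they differ by
$O(\rho)$ in $L^1$ from their weighted averages over balls of radius $\rho$, and
for each $\rho$ these averages are uniformly Lipschitz. Hence $w_i$ converges
strongly on $B(p,3/2)$ to a bounded function $h\geq0$. By this we mean that
$\int f_i\,\chi(w_i)\,dm_i\to\int f\,\chi(h)\,d\nu$ whenever $\chi$ is continuous
and $f_i$ converges uniformly to a continuous function $f$ of compact support. The
first bound in (\ref{basic}) shows that $h>0$ almost everywhere. As $W$ is the
mollification of $(u_i)_*(w_im_i)$, Lemma~\ref{flux} gives
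\begin{equation}\label{lebesgue}
\mu_*(h\nu)=c_0\,dy\quad\text{on }U.
\end{equation}

\begin{lem}\label{V}
$\mu_*\nu=c_0V\,dy$ on $U$, for a positive superharmonic function $V$.
\end{lem}
\begin{proof}
Let $\varphi\geq0$ be smooth with compact support in $U$, and let $1/2\leq q<1$.
Let $w_{i,q}$ be the function of Lemma~\ref{super} for $u_i$ and this $q$. It
differs from $w_i$ by $O(\delta_i^2)$, and $w_{i,q}\geq\delta_i^2$. Since $u_i$ is
harmonic,
$$\Delta(\varphi\circ u_i)=w_{i,q}\,(\Delta\varphi)\circ u_i
+O\big(\delta_i\sqrt{w_{i,q}}\big).$$
As $w_{i,q}^{-q}$ is superharmonic, we get
$$0\geq\int w_{i,q}^{-q}\,\Delta(\varphi\circ u_i)\,dm_i
=\int w_{i,q}^{1-q}\,(\Delta\varphi)\circ u_i\,dm_i+O(\delta_i^{2-2q}).$$
Letting $i\to\infty$ and then $q\to1$ gives $\int\Delta\varphi\,d(\mu_*\nu)\leq0$.
So $\mu_*\nu$ is represented by a superharmonic function $c_0V$. By
(\ref{lebesgue}), $V\geq1/\sup h$.
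\end{proof}

\begin{prop}\label{homeo}
The map $\mu:O\to U$ is a homeomorphism, and $d(x,x')\leq d_V(\mu(x),\mu(x'))$
for all $x,x'\in O$.
\end{prop}
\begin{proof}
Fix $x_0\in O$ and points $x_{0,i}\to x_0$. Let $f=d(x_0,\cdot)$ and
$f_i=d(x_{0,i},\cdot)$. We show that $f$ descends to $U$, by averaging $f_i$ over
the fibers of $u_i$. By (\ref{gram}), the operator norm of $du_i$ is at most
$\sqrt{w_i}+C\delta_i$. So (\ref{dW}) gives
$$|\nabla W_{f_i}|\leq H_i+o(1)\ \text{ on }U,\qquad\text{where}\quad
H_i(y)=\int_\Omega\kappa(y-u_i)\sqrt{w_i}\,dm_i.$$
By H\"older's inequality,
$$H_i^5\leq W^4\int_\Omega\kappa(y-u_i)\,w_i^{-3/2}dm_i,\qquad
H_i^2\leq W\int_\Omega\kappa(y-u_i)\,dm_i.$$
The first inequality and (\ref{basic}) bound $\nabla W_{f_i}$ in $L^5(U)$. By
Morrey's inequality, $W_{f_i}/c_0$ converges uniformly, and weakly in $W^{1,5}$,
to a function $F$ whose $C^{2/5}$ norm is at most $C$. The right hand side of the
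second inequality converges weakly to $c_0^2V\,dy$, by Lemma~\ref{V}. Hence
\begin{equation}\label{gradF}
|\nabla F|^2\leq V\quad\text{almost everywhere.}
\end{equation}

Since $f_i$ is $1$-Lipschitz, Lemma~\ref{sheet} gives
$$\int_{\Omega_5}\big|W_{f_i}(u_i)-W(u_i)f_i\big|\,w_i\,dm_i
\leq\int d(x,x')\,d\Pi\leq Cs_i^{1/5}.$$
In the limit, $\int_O|F\circ\mu-f|\,h\,d\nu=0$. The measure $h\nu$ has full
support, so $f=F\circ\mu$ on $O$. Thus
$$d(x_0,x)=F(\mu(x))-F(\mu(x_0))\leq C|\mu(x)-\mu(x_0)|^{2/5}.$$
As $x_0$ was arbitrary, $\mu$ is injective with a H\"older continuous inverse.
Its image is closed in $U$ because $\mu$ is proper, and dense by
(\ref{lebesgue}). So $\mu$ is a homeomorphism onto $U$.

Finally, for any radial mollifier $\kappa_0$, (\ref{gradF}) gives
$|\nabla(F*\kappa_0)|^2\leq V*\kappa_0\leq V$ at every point where the
convolutions are defined. Integrating along a curve from $\mu(x_0)$ to $\mu(x)$
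and letting the mollifier shrink, we find that $d(x_0,x)$ is at most the
$V$-length of the curve.
\end{proof}

\begin{prop}\label{isom}
The map $\mu$ is an isometry from $B(p,1/4)$ onto the ball of radius $1/4$ about
$\mu(p)$ in $(U,d_V)$.
\end{prop}
\begin{proof}
Since $\mu$ is injective, (\ref{lebesgue}) and Lemma~\ref{V} show that
$h=1/(V\circ\mu)$ almost everywhere on $O$. Let $x\in O$ and $0<a<V(\mu(x))$. By
the lower semicontinuity of $V$, we have $h\leq1/a$ almost everywhere on a small
ball about $x$. The functions $(w_i-1/a)_+$ are subharmonic and tend to zero in
$L^1$ on the corresponding balls in $M_i$. By (c), they tend to zero uniformly on
the balls of half the radius. There the operator norm of $du_i$ is at most
$a^{-1/2}+o(1)$, so $\mu$ is $a^{-1/2}$-Lipschitz near $x$.

It follows that for every rectifiable curve $\gamma$ in $O$, the $V$-length of
$\mu\circ\gamma$ is at most the length of $\gamma$. Two points of $B(p,1/4)$ are
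joined by a minimizing geodesic inside $B(p,1/2)\subset O$. So
$d_V(\mu(x),\mu(x'))\leq d(x,x')$ on $B(p,1/4)$. Together with
Proposition~\ref{homeo}, this proves the claim.
\end{proof}

We can now state the description of the limit in general.

\begin{thm}\label{thmB}
Let $(M_i,p_i)$ be hyperk\"ahler four-manifolds such that $B(p_i,2)$ has compact
closure and $\vol B(p_i,1)\to0$. Let $(X,d,\nu)$ be a measured Gromov-Hausdorff
limit of the balls $B(p_i,1)$, with their volumes normalized to one, and let
$x\in X$ be at distance less than $1$ from the base point.

If some tangent cone at $x$ is $\R^3$, then a neighborhood of $x$ is isometric to
an open subset of a Gibbons-Hawking limit $(U,d_V,V\,dy)$, by a map which takes
$\nu$ to a constant multiple of $V\,dy$. Conversely, every Gibbons-Hawking limit
arises locally as a collapsed limit of hyperk\"ahler four-manifolds.

In particular, if $X$ is three-dimensional, in the sense that $\nu$-almost every
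point has $\R^3$ as a tangent cone, then $X$ contains an open dense subset of full
measure which is a topological three-manifold.
\end{thm}
\begin{proof}
Choose points $x_i\to x$. By the assumption on the tangent cone, there is a fixed
$\rho>0$ such that $(M_i,\rho^{-2}g_i,x_i)$ is $\eta_*$-close to $\R^3$ for all
large $i$. The unit balls of these manifolds still have volumes tending to zero.
The first assertion follows from Lemma~\ref{V} and Propositions~\ref{homeo}
and~\ref{isom}, on replacing $V$ by $\rho^2V$. The converse is
Proposition~\ref{converse}. For the last assertion, take the union of the
neighborhoods just found. It is open and of full measure, and it is dense because
$\nu$ has full support.
\end{proof}

Two remarks show in what sense these results are sharp.

\begin{nb}\label{rmk1}
The word ``topological'' in Theorem~\ref{thmB} cannot be replaced by
``Riemannian''. Take $V=1+\sum_j2^{-j}|y-y_j|^{-1}$, where the points $y_j$ are
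distinct and dense in $U$. As $\rho\to0$, the potentials $\rho V(y_j+\rho y)$
converge from above to $2^{-j}|y|^{-1}$ in $L^2_{\mathrm{loc}}$. By the argument
of Proposition~\ref{converse}, the tangent cone at $y_j$ is the cone over a round
sphere of radius $1/2$. So no open subset of this limit is a Riemannian manifold.

Nor need the open set be all of $X$. Foscolo's metrics on the K3 surface
\cite{Foscolo} collapse to $T^3/\{\pm1\}$, which is not a manifold at its eight
singular points. We have not determined whether, in the absence of an energy
bound, the complement of the open set always consists of isolated points modeled
topologically on $\R^3/\{\pm1\}$.
\end{nb}

\begin{nb}
The error in Theorem~\ref{thmA} cannot be removed. After rescaling, Foscolo's
metrics contain balls of arbitrarily small volume to which the theorem applies.
But on a simply connected real analytic Riemannian manifold every local Killing
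field extends globally \cite{Nomizu}, and a Ricci-flat K3 surface has no nonzero
Killing field. It would be interesting to know whether the error is always
exponentially small in a negative power of the volume.
\end{nb}

\end{document}
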